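\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\title[Superrigidity for arbitrary CAT(0) targets]{Superrigidity for arbitrary CAT(0) targets\\ via the heat flow on compact groups}
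\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We establish geometric superrigidity for non-evanescent actions of lattices in higher rank simple Lie groups on complete CAT(0) spaces. The lattice need not be cocompact, and the target need not be smooth, locally compact or of finite rank.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Geometric superrigidity}
Margulis' superrigidity theorem \cite{Margulis} describes the actions of higher rank lattices on symmetric spaces and Bruhat--Tits buildings. Its geometric counterpart asks whether an action on a nonpositively curved space must preserve a copy of the symmetric space of the ambient group. Harmonic maps gave positive answers for Riemannian targets \cite{Corlette,MSY} and for Euclidean buildings \cite{GS}. Duchesne \cite[Theorem 1.2]{Duchesne} carried the method over to torsion free uniform lattices acting on Hilbert manifolds of finite telescopic dimension. These proofs rest on a Bochner formula, which requires some regularity of the target.

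General CAT(0) targets are understood for lattices in products, thanks to Monod \cite{Monod}, Gelander, Karlsson and Margulis \cite{GKM}, and Caprace and Lytchak \cite{CL}. In that case the action extends to the ambient group, but a convex orbit is not provided. Some non-uniform lattices in simple groups, such as $\mathrm{SL}_n(\Z)$, were treated through bounded generation for certain proper targets \cite{CM1}. As far as we know, the general case of a lattice in a simple group has remained open.

In this article CAT(0) spaces are complete, and actions are isometric and continuous. Following \cite{Monod}, an action of a $\sigma$-compact locally compact group on a CAT(0) space $Y$ is \emph{non-evanescent} if, for some compact subset $\Omega$ of the group, the function $y\mapsto\sup_{g\in\Omega}d(gy,y)$ has bounded sublevel sets. When $Y$ is proper, this means that no point of $\partial Y$ is fixed. Here is our main result.

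\begin{theorem}\label{main}
Let $G$ be a connected semisimple Lie group with finite center, all of whose simple factors have real rank at least $2$. Let $\Gamma$ be an irreducible lattice of $G$ and let $Y$ be any complete CAT(0) space.

If $\Gamma$ acts non-evanescently on $Y$ without fixed point, then a nontrivial product of irreducible factors of the symmetric space of $G$, each suitably rescaled, embeds isometrically and $\Gamma$-equivariantly in $Y$.
\end{theorem}

The embedding preserves distances, so its image is convex. A CAT(0) space has \emph{finite telescopic dimension} if the dimensions of its asymptotic cones are bounded. On such a space, an action without fixed point in $Y\cup\partial Y$ is non-evanescent \cite[Proposition 1.8]{CL}. Thus, for the groups $G$ above, Theorem~\ref{main} removes from \cite[Theorem 1.2]{Duchesne} the Riemannian structure, cocompactness and torsion freeness, and it replaces the dimension bound by a weaker hypothesis. When factors of rank one are allowed, the conclusion has to be modified (Remark~\ref{rankone}), and we obtain the following.

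\begin{corollary}\label{telescopic}
Let $G=G_1\times\dots\times G_k$ be a product of noncompact connected simple Lie groups with finite center, of total rank at least $2$. Let an irreducible lattice $\Gamma<G$ act on a CAT(0) space $Y$ of finite telescopic dimension, without fixed point in $Y\cup\partial Y$.

Then $\Gamma$ preserves a closed convex subspace $Y_1\times\dots\times Y_k$, on which it acts through continuous actions of the $G_i$ on the $Y_i$. Whenever $G_i$ has rank at least $2$, the factor $Y_i$ is a point or a rescaled copy of the symmetric space of $G_i$.
\end{corollary}

Both statements come from a CAT(0) version of the Karpelevich--Mostow theorem. It answers, in higher rank, a question of Caprace and Monod \cite[\S7]{CM2}.

\begin{theorem}\label{orbit}
Let $G$ be a connected simple Lie group with finite center and real rank at least $2$, and let $K$ be a maximal compact subgroup. For any non-evanescent action of $G$ on a CAT(0) space $Z$, there are a point $z\in Z$ and $\lambda\geq0$ such that $d(gz,g'z)=\lambda\, d(gK,g'K)$ for all $g,g'\in G$.
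\end{theorem}

Let us outline the proof. The group $G$ is generated by compact subgroups attached to the walls of an affine Weyl alcove. We show that their fixed point sets meet at angles at least as large as those of the alcove (Section~\ref{sec:angles}). For this we run the heat flow of a compact group, passing to a tangent cone after each step. Since the alcove is Euclidean, all these inequalities are equalities at a suitable point. The study of the equality case (Section~\ref{sec:equality}) then yields a $K$-fixed point lying on a flat.

Angle criteria for fixed points are due, in Hilbert spaces, to Dymara and Januszkiewicz \cite{DJ} and Kassabov \cite{Kassabov}. Spectral gaps in tangent cones were used by Wang \cite{Wang} and by Izeki and Nayatani \cite{IN}. A heat flow proof of a related sharp inequality on spheres appears in \cite{CLL}. The passage from $G$ to $\Gamma$ follows Monod's induction \cite{Monod}.

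\begin{remark}\label{rankone}
Some restriction on factors of rank one is necessary, also in the statement of \cite[Theorem 1.2]{Duchesne}. Let an irreducible lattice of $\mathrm{PSL}_2(\R)^2$ act on the infinite dimensional hyperbolic space through its dense projection to one factor and an irreducible representation from \cite{DP,MP}. By irreducibility, it fixes no point, not even at infinity, and preserves no hyperbolic plane.
\end{remark}

\begin{remark}
In Theorem~\ref{main}, non-evanescence cannot be weakened to the absence of fixed points at infinity. Let $(X,d)$ be the symmetric space of $G$ and $o\in X$. Let $C_n$ be the Euclidean cone over $(X,d/n)$, pointed at the unit vector $o$, and let $Y$ be the $\ell^2$-product of these CAT(0) spaces. The lattice fixes only the apex in $C_n\cup\partial C_n$, so it fixes nothing in $Y\cup\partial Y$. The squared displacement of the base point by $g$ is at most $\sum_n\min(2,d(o,go)/n)^2=O(d(o,go))$. Hence all translation lengths vanish, and no factor of $X$ embeds equivariantly.
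\end{remark}

\subsection{Fixed point properties}
Farb conjectured that lattices of rank $r$ fix a point in every CAT(0) complex of dimension less than $r$. This was recently proved by Bader, Bader, Bader and Sauer \cite{BBBS}, whose method also gives finite orbits in contractible complexes. For CAT(0) targets, Theorem~\ref{main} goes beyond the rank. Dimension means geometric dimension, as in \cite{CL}.

\begin{corollary}\label{fixed}
Let $\Gamma<G$ be as in Theorem~\ref{main}.
\begin{enumerate}[(i)]
\item Let $d$ be the least dimension of an irreducible factor of the symmetric space of $G$. Every action of $\Gamma$ on a CAT(0) space of dimension less than $d$ has a fixed point.
\item Every cellular action of $\Gamma$ on a CAT(0) piecewise Euclidean or piecewise hyperbolic complex with finitely many shapes of cells has a fixed point, whatever the dimension.
\end{enumerate}
\end{corollary}

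The action on a factor shows that the bound in (i) is optimal.

\section{Energy of orbits}
\subsection{CAT(0) spaces}
We refer to \cite{BH,Sturm} for the facts in this subsection. We write $(1-\lambda)w+\lambda w'$ for the points of the segment $[w,w']$, and $Z^L$ for the fixed point set of a group $L$. The CAT(0) inequality reads
\begin{equation}\label{CN}
d(z,(1-\lambda)w+\lambda w')^2\leq(1-\lambda)d(z,w)^2+\lambda d(z,w')^2-\lambda(1-\lambda)d(w,w')^2.
\end{equation}
For four points, put $\Pi=d(a,b')^2+d(a',b)^2-d(a,b)^2-d(a',b')^2$, and let $m,m'$ be the midpoints of $[a,b]$ and $[a',b']$. Reshetnyak's inequality and \eqref{CN} give respectively
\begin{align}
|\Pi|&\leq2\,d(a,a')\,d(b,b'),\label{Resh}\\
4\,d(m,m')^2&\leq d(a,a')^2+d(b,b')^2+\Pi.\label{mid}
\end{align}

A decreasing family of nonempty bounded closed convex sets has nonempty intersection. Barycenters satisfy Jensen's inequality, and the barycenters of two maps $f,f'$ from a probability space are at distance at most $\int d(f,f')$. If $L$ is compact, the barycenter of the orbit $Lw$ is the projection of $w$ to $Z^L$.

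In a CAT(0) Euclidean cone, let $|w|$ be the distance to the apex and put $2\langle v,w\rangle=|v|^2+|w|^2-d(v,w)^2$. The function $\langle v,\cdot\rangle$ is homogeneous, concave and $|v|$-Lipschitz. The completed tangent cone $T_oZ$ is such a cone, and $\log_o\colon Z\to T_oZ$ is $1$-Lipschitz and preserves the distance to $o$. If $o$ is the barycenter of $\mu$, then
\begin{equation}\label{bary}
\int\langle\log_ow,v\rangle\,d\mu(w)\leq0\qquad\text{for all }v\in T_oZ.
\end{equation}

\subsection{Lipschitz points}
Let a compact Lie group $L$ act on a CAT(0) space $Z$, and fix an invariant scalar product on its Lie algebra $\fl$, with norm $\|\cdot\|$. For $u\in\fl$ and $w\in Z$, put
\[|u|_w=\sup_{t>0}\frac{d(e^{tu}w,w)}{t}=\lim_{t\to0^+}\frac{d(e^{tu}w,w)}{t}.\]
This is a convex lower semicontinuous function of $w$, and it does not increase under equivariant $1$-Lipschitz maps. We say that $w$ is \emph{Lipschitz} if its orbit map is Lipschitz, that is, if $|u|_w$ is finite on a basis of $\fl$. In that case $|\cdot|_w$ is a seminorm. Inequality \eqref{Resh} for the points $e^{\pm tu}w,e^{\pm tv}w$ gives $2|u|_w^2+2|v|_w^2\leq|u+v|_w^2+|u-v|_w^2$. Substituting $u\pm v$ for $u,v$ gives equality, as in \cite{KS}. So $q_w=|\cdot|_w^2$ is a quadratic form. We denote quadratic forms and their polar forms by the same letter.

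The \emph{energy} is $E(w)=\tr q_w$ if $w$ is Lipschitz, and $+\infty$ otherwise. It is convex, lower semicontinuous and $L$-invariant. Lipschitz points are dense, as one sees by taking barycenters of orbits with respect to smooth densities on $L$.

For positive semidefinite forms $q,q'$ on $\fl$, let
\[N(q,q')=\min\sum_i\sqrt{q(u_i)q'(u_i)},\]
the minimum being over orthonormal bases. For Lipschitz points, put $N(w,w')=N(q_w,q_{w'})$ and
\[B(w,w')=E(w)+E(w')-2N(w,w')=\max\sum_i\big(|u_i|_w-|u_i|_{w'}\big)^2.\]
These are the fidelity and the squared Bures distance of quantum information theory \cite{FC}. Note that $\sqrt B$ satisfies the triangle inequality and that
\begin{equation}\label{convex}
E((1-\lambda)w+\lambda w')\leq(1-\lambda)^2E(w)+2\lambda(1-\lambda)N(w,w')+\lambda^2E(w').
\end{equation}
A \emph{realization} of $q$ is a linear map $A\colon\fl\to\R^{2\dim\fl}$ with $|Au|^2=q(u)$.

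\begin{lemma}\label{fidelity}
For any realization $A'$ of $q'$, there is a realization $A$ of $q$ with $\tr(A^*A')\geq N(q,q')$.
\end{lemma}
\begin{proof}
By approximation we may assume that $A'$ is injective. Then $q=q'(S\,\cdot)$ for a symmetric operator $S\geq0$. Take $A=A'S$ and compute the trace in an eigenbasis of $S$.
\end{proof}

\begin{lemma}\label{two}
Let $w_+,w_-$ be Lipschitz points with midpoint $m$. The function $U(g)=d(gw_+,w_-)^2$ is $C^{1,1}$, with second derivatives bounded in terms of $E(w_\pm)$. There are realizations $A_\pm$ of $q_{w_\pm}$ such that $2|u|_m\leq|(A_++A_-)u|$ and
\begin{equation}\label{curl}
\langle A_+u,A_-v\rangle-\langle A_+v,A_-u\rangle=-\tfrac12\,dU([u,v])
\end{equation}
for all $u,v\in\fl$, where $dU$ is the differential at the identity.
\end{lemma}
\begin{proof}
By \eqref{Resh},
\[|U(gg_0)+U(h^{-1}g_0)-U(g_0)-U(h^{-1}gg_0)|\leq2\,d(g_0w_+,gg_0w_+)\,d(w_-,hw_-).\]
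This bounds the distributional second derivatives of $U$. Assume first that $U$ is twice differentiable at the identity, say $U(e^v)=U(1)+dU(v)+P(v,v)+o(\|v\|^2)$. Then
\[b(u,v):=\lim_{t\to0}\frac{U(e^{tu})+U(e^{-tv})-U(1)-U(e^{-tv}e^{tu})}{2t^2}=P(u,v)-\tfrac14dU([u,v]),\]
and $|b(u,v)|\leq|u|_{w_+}|v|_{w_-}$. The form $q_{w_+}(u)+2b(u,v)+q_{w_-}(v)$ on $\fl\oplus\fl$ is therefore positive semidefinite, so it can be written $|A_+u+A_-v|^2$. This gives \eqref{curl}, and \eqref{mid} gives the bound at $m$.

In general, apply this case to $(g_0w_+,w_-)$, where $g_0\to1$ through points of twice differentiability, and use lower semicontinuity.
\end{proof}

Fix $u\in\fl$. The \emph{slope} of $|u|$ at a Lipschitz point $w$ is
\[\sigma(w)=\sup\big\{(|u|_w-|u|_z)_+/d(w,z)\ :\ z\neq w\text{ Lipschitz}\big\}\in[0,\infty].\]
It measures the curvature of the orbit $e^{tu}w$.

\begin{lemma}\label{curvature}
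Let $\varphi(t)=d(e^{tu}w,w)^2$ and $\Delta(t)=|u|_w^2t^2-\varphi(t)$.
\begin{enumerate}[(i)]
\item For almost every $t$, the midpoint $m$ of $[w,e^{tu}w]$ satisfies $\Delta''(t)\leq4(|u|_w^2-|u|_m^2)$.
\item Assume $|u|_w>0$ and put $\kappa=|u|_w\sigma(w)$. Then $\Delta(t)/t^4\to\kappa^2/12$ as $t\to0$. If $\kappa<\infty$, then $\Delta'(t)/t^3\to\kappa^2/3$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{mid}, $4d(m,e^{hu}m)^2\leq2\varphi(h)+\varphi(t+h)+\varphi(t-h)-2\varphi(t)$. This gives (i).

Let $m_t$ be the midpoint of $e^{\pm tu}w$. By \eqref{CN}, $d(w,m_t)^2\leq\Delta(2t)/4-\Delta(t)$. For a Lipschitz point $z$, \eqref{Resh} and \eqref{CN} give
\begin{align*}
2t^2|u|_w|u|_z&\geq d(e^{tu}w,z)^2+d(e^{-tu}w,z)^2-2d(w,z)^2\\
&\geq\tfrac12\varphi(2t)-4\,d(w,z)\,d(w,m_t).
\end{align*}
Hence $\liminf d(w,m_t)/t^2\geq\kappa/2$. The function $a(t)=\Delta(t)/t^2$ tends to $0$ and thus satisfies $\liminf(a(2t)-a(t))/t^2\geq\kappa^2/4$. Summing over dyadic scales, we get $\liminf\Delta(t)/t^4\geq\kappa^2/12$.

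Now let $\kappa<\infty$. Since $|u|_w^2-|u|_{m_t}^2\leq2\kappa\,d(w,m_t)$, part (i) gives
\[\Delta''(2t)\leq8\kappa\sqrt{\Delta(2t)/4-\Delta(t)}.\]
In particular $\Delta''\leq4\kappa\sqrt\Delta$. Integrating twice, $\Delta=O(t^4)$, so $c=\operatorname{ess\,lim\,sup}_{t\to0}\Delta''(t)/t^2$ is finite. The lower bound on $\Delta$ gives $c\geq\kappa^2$ and $4c\leq8\kappa\sqrt{c/3-\kappa^2/12}$. The latter means $(c-\kappa^2)(3c-\kappa^2)\leq0$. Thus $c=\kappa^2$ and $\Delta(t)/t^4\to\kappa^2/12$. As $\Delta''\leq O(t^2)$, comparing $\Delta'(t)$ with the difference quotients between $t$ and $(1\pm\lambda)t$, for small $\lambda$, gives the last assertion.
\end{proof}

\subsection{The resolvent}
For $s>0$ and $a\in Z$, let $Ja$ be the unique minimizer of $d(a,\cdot)^2+sE$. The map $J$ is $L$-equivariant. It is one step of the discrete heat flow of \cite{Jost,Mayer}.

\begin{lemma}\label{resolvent}
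Let $w=Ja$ and $w'=Ja'$, with midpoint $m$. Put $s\rho=d(a,a')^2-d(w,w')^2$ and $sR=\max(d(a,w),d(a',w'))$. Then $\rho\geq2B(w,w')$, and for every $z\in Z$,
\[E(w)+E(w')-2E(z)\leq\rho/2+4R\,d(z,m).\]
\end{lemma}
\begin{proof}
Minimality and \eqref{CN} give
\[s(E(z)-E(w))\geq b(z):=d(a,w)^2+d(w,z)^2-d(a,z)^2.\]
Define $b'$ likewise. Let $z_\lambda=(1-\lambda)w+\lambda w'$. By \eqref{CN}, $b(z_\lambda)\geq\lambda b(w')$ and $b'(z_{1-\lambda})\geq\lambda b'(w)$. By \eqref{Resh}, $b(w')+b'(w)\geq-s\rho$. Thus
\[b(z_\lambda)+b'(z_{1-\lambda})\geq-\lambda s\rho.\]
With \eqref{convex}, this gives $2\lambda(1-\lambda)B(w,w')\leq\lambda\rho$, and we let $\lambda\to0$. For the second assertion take $\lambda=1/2$ and note that $b,b'$ are $2sR$-Lipschitz by \eqref{Resh}.
\end{proof}

\section{Angles between fixed point sets}\label{sec:angles}
Let $G,K$ be as in Theorem~\ref{orbit}. We endow $\fg=\fk\oplus\fp$ with the scalar product given by the Killing form and the Cartan involution. Let $\fa\subset\fp$ be maximal abelian, let $\Sigma\subset\fa^*\simeq\fa$ be the restricted root system, and let $M$ be the centralizer of $\fa$ in $K$. For $\gamma\in\Sigma$, let $\fk_\gamma$ and $\fp_\gamma$ be the intersections of $\fg_\gamma\oplus\fg_{-\gamma}$ with $\fk$ and $\fp$. Let $K_\gamma$ be the group generated by $M$ and $\exp(\fk_\gamma\oplus\fk_{2\gamma})$. It centralizes $\ker\gamma$, and it contains an element $\omega_\gamma$ that acts on $\fa$ as the reflection in $\ker\gamma$.

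Two independent roots $\alpha,\beta$ form an \emph{admissible pair} if they are a base of the root system $\Sigma_0=\Sigma\cap(\Z\alpha+\Z\beta)$. Their angle is then $\pi-\theta$, where $\theta=\pi/\ell$ and $\ell\in\{2,3,4,6\}$. Fix such a pair. Let $L$ be the group generated by $M$ and $\exp\fl$, where
\[\fl=\fm\oplus\bigoplus_{\gamma\in\Sigma_0^+}\fk_\gamma.\]
The groups $K_\gamma$ and $L$ are compact, because their Lie algebras are intersections of $\fk$ with self-normalizing subalgebras of $\fg$.

\begin{proposition}\label{angle}
Let $L$ act on a CAT(0) space $Z$, and let $x\in Z^{K_\alpha}$ and $y\in Z^{K_\beta}$.
\begin{enumerate}[(i)]
\item We have $d(x,y)\geq\sin\theta\; d(x,Z^L)$.
\item If equality holds and $\theta<\pi/2$, then $d(x,\omega_\beta x)=2\,d(x,y)$.
\end{enumerate}
\end{proposition}

We prove (i) here and (ii) in the next section. Let $\fc$ be the sector $\{\alpha\geq0,\beta\geq0\}$ of the plane $\R\alpha+\R\beta$. It has angle $\theta$ and is spanned by unit vectors $H_\alpha\in\ker\alpha$ and $H_\beta\in\ker\beta$. Fix an orthonormal basis $(u_i)$ of $\fm^\perp\subset\fl$ with $u_i\in\fk_{\gamma_i}$, $\gamma_i\in\Sigma_0^+$. Completed by a basis of $\fm$, it will be called the \emph{root basis}. Note that $q_w$ vanishes on $\fm$ when $w$ is $M$-fixed.

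\begin{lemma}\label{wirtinger}
If $x$ and $y$ are Lipschitz, then $B(x,y)\geq\sin^2\theta\,E(x)$. If equality holds and $\theta<\pi/2$, then the root basis attains $N(x,y)$, and there are $c_i\geq0$ such that
\[|u_i|_x=c_i\gamma_i(H_\alpha),\quad|u_i|_y=c_i\gamma_i(\cos\theta\,H_\beta),\quad\sum_ic_i^2\gamma_i(H)^2=E(x)\|H\|^2\ \ (H\in\fc).\]
\end{lemma}
\begin{proof}
Let $H_j$, $j\in\Z/2\ell\Z$, be the images of $H_0=H_\alpha$ and $H_1=H_\beta$ under the dihedral group $\langle M,\omega_\alpha,\omega_\beta\rangle/M$, in cyclic order. Let $w_j$ be the corresponding images of $x$ and $y$. For $\lambda>0$, put $a_{ij}=|u_i|_{w_j}$ for $j$ even and $a_{ij}=\lambda|u_i|_{w_j}$ for $j$ odd.

For each $i$ there are two opposite indices $j$ with $\gamma_i(H_j)=0$, and there $a_{ij}=0$. The top eigenvalue of the path with $\ell-1$ vertices is $2\cos\theta$, so
\[\sum_ja_{ij}a_{i,j+1}\leq\cos\theta\sum_ja_{ij}^2.\]
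Equality forces $a_{ij}$ to be proportional to $\gamma_i(H_j)$ on the half circle $\gamma_i\geq0$. Each pair $\{w_j,w_{j+1}\}$ is a translate of $\{x,y\}$, so summing over $i$ gives $2\lambda N(x,y)\leq\cos\theta\,(E(x)+\lambda^2E(y))$. Hence $N(x,y)\leq\cos\theta\sqrt{E(x)E(y)}$, and
\[B(x,y)\geq\sin^2\theta\,E(x)+\big(\sqrt{E(y)}-\cos\theta\sqrt{E(x)}\big)^2.\]
If $B(x,y)=\sin^2\theta\,E(x)$, then $E(y)=N(x,y)=\cos^2\theta\,E(x)$, and all the inequalities above are equalities for $\lambda=1/\cos\theta$. The remaining assertions follow, the last one by polarization in the basis $H_\alpha,H_\beta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{angle}(i)]
We may assume $d(x,Z^L)=1$. Fix $s>0$. We define $L$-spaces $Z_n$ and equivariant $1$-Lipschitz maps $Z\to Z_n$, $w\mapsto w_n$, starting from the identity of $Z_0=Z$. If $o$ is the projection of $x_{n-1}$ to $Z_{n-1}^L$, we put
\[Z_n=T_oZ_{n-1},\qquad\hat w_n=\log_ow_{n-1},\qquad w_n=J\hat w_n.\]
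Lemma~\ref{resolvent} gives
\begin{equation}\label{dissipation}
d(w_n,w'_n)^2+2s\sum_{k=1}^nB(w_k,w'_k)\leq d(w,w')^2.
\end{equation}
Let $u\in\fl$ be a unit vector and let $Z^u$ be the fixed point set of $\exp\R u$. Take $w'$ in $Z^L$ or in $Z^u$. Since $|u|_{w_n}$ is nonincreasing in $n$, we get
\begin{equation}\label{smoothing}
2ns\,E(w_n)\leq d(w,Z^L)^2,\qquad2ns\,|u|_{w_n}^2\leq d(w,Z^u)^2.
\end{equation}
By the definition of $J$,
\begin{equation}\label{step}
d(\hat w_n,w_n)^2\leq s\,(E(w_{n-1})-E(w_n)).
\end{equation}

Let $r_n=d(x_n,Z_n^L)$, $d_n=d(\hat x_n,x_n)$ and $\eta(s)=\inf_{z\in Z}(d(x,z)^2+sE(z))$. We have $d_1^2+sE(x_1)\leq\eta(s)$, so $\sum d_n^2\leq\eta(s)$ by \eqref{step}. By density of Lipschitz points, $\eta(s)\to0$ as $s\to0$.

In the cone $Z_n$ the energy is homogeneous of degree two. Minimality of $x_n$ along its ray gives $\langle\hat x_n,x_n\rangle=|x_n|^2+sE(x_n)$, that is,
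\[r_{n-1}^2=|\hat x_n|^2=|x_n|^2+2sE(x_n)+d_n^2.\]
For $v\in Z_n^L$ we have $\langle\hat x_n,v\rangle\leq0$ by \eqref{bary}, so $\langle x_n,v\rangle\leq d_n|v|$. Therefore
\begin{equation}\label{apex}
|x_n|^2-d_n^2\leq r_n^2\leq|x_n|^2.
\end{equation}
Summing, we obtain
\begin{equation}\label{radius}
r_n^2+2s\sum_{k=1}^nE(x_k)\geq1-2\eta(s).
\end{equation}
Since $x_n$ is $M$-fixed, its orbit has diameter $O(\sqrt{E(x_n)})$, so $r_n\to0$ by \eqref{smoothing}. Now \eqref{dissipation}, Lemma~\ref{wirtinger} and \eqref{radius} give $d(x,y)^2\geq\sin^2\theta\,(1-2\eta(s))$. We let $s\to0$.
\end{proof}

\section{The equality case}\label{sec:equality}
We keep the notation above and assume that $\theta<\pi/2$, $d(x,Z^L)=1$ and $d(x,y)=\sin\theta$. The model for this situation is the linear action of $L$ on $\fp$, with $x=H_\alpha$ and $y=\cos\theta\,H_\beta$. For rational $\tau\in[0,1]$, put
\[w^\tau=(1-\tau)x+\tau y,\qquad H^\tau=(1-\tau)H_\alpha+\tau\cos\theta\,H_\beta.\]

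\subsection{A limit cone}
For a rational subdivision $0=\tau_0<\dots<\tau_p=1$, put
\[\Theta_n=\sum_j\frac{B(w_n^{\tau_j},w_n^{\tau_{j+1}})}{\tau_{j+1}-\tau_j}-\sin^2\theta\,E(x_n).\]
The sum is at least $B(x_n,y_n)$, so $\Theta_n\geq0$. From \eqref{dissipation} and \eqref{radius} we get
\begin{equation}\label{slack}
\Big(\sum_j\frac{d(w_n^{\tau_j},w_n^{\tau_{j+1}})^2}{\tau_{j+1}-\tau_j}-\sin^2\theta\,r_n^2\Big)+2s\sum_{k=1}^n\Theta_k\leq2\eta(s).
\end{equation}
The term in parentheses is nonnegative by Proposition~\ref{angle}(i).

Fix $h>0$. For a large integer $P$, let $s=h/P$ and choose $n\in\{P+1,\dots,2P\}$ uniformly at random. Constants $C$ may depend on $h$ but not on $P$. For a unit vector $u\in\fl$, consider the following nonnegative random variables.
\begin{itemize}
\item The variable $\Theta_n$. Its mean is at most $\eta(s)/h$, by \eqref{slack}.
\item $R(\tau)=d(\hat w_n^\tau,w_n^\tau)/s$. Its square has mean at most $C$, by \eqref{smoothing} and \eqref{step}.
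\item $\rho(\tau,u,t)=\big(d(w^\tau_{n-1},e^{tu}w^\tau_{n-1})^2-d(w^\tau_n,e^{tu}w^\tau_n)^2\big)/s$. By telescoping and \eqref{smoothing}, its mean is at most $Ct^2d(w^\tau,Z^u)^2$. This is at most $Ct^2\tau^2$ if $u\in\fk_\alpha$.
\item $\Delta(\tau,u,t)=t^2|u|^2_{w^\tau_n}-d(w^\tau_n,e^{tu}w^\tau_n)^2$. Lemma~\ref{curvature}(i) and Lemma~\ref{resolvent} with $z=m$ give $\partial_t^2\Delta\leq4(E(w_n^\tau)-E(m))\leq\rho$. So its mean is at most $Ct^4$.
\end{itemize}

Restrict $t$ to the powers of $1/2$, and $u$ to a countable set $\mathcal D$ that is dense in the unit spheres of $\fl$ and of each $\fk_\gamma$. We then have countably many variables. Along a subsequence of $P$, their joint laws converge to a probability measure on the compact space $[0,\infty]^{\mathbb N}$, and the bounds on the means persist. By Fatou's lemma, almost every point for this measure satisfies
\begin{equation}\label{good}
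\begin{gathered}
\Theta=0,\qquad R(\tau)<\infty,\qquad\liminf_{t\to0}\frac{\Delta(\tau,u,t)}{t^4}<\infty,\\
\liminf_{\delta\to0}\ \liminf_{t\to0}\frac{\rho(\delta\tau,u,t)}{\delta^2t^2}<\infty\quad\text{if }u\in\fk_\alpha,
\end{gathered}
\end{equation}
for all choices of the parameters, where $\delta$ runs through the powers of $1/2$. The same holds with $1-\delta\tau$ in place of $\delta\tau$ if $u\in\fk_\beta$. Pick such a point in the support of the measure. There is a sequence of pairs $(P,n)$, with $P\to\infty$, along which all our variables converge to its coordinates. From now on $R,\rho,\Delta$ denote these limits.

Take an ultralimit of the corresponding cones $Z_n$, based at their apices. Let $T$ be the closed convex subcone of points with continuous orbit map. We keep the names $x,y,w^\tau$ for the limits of $x_n,y_n,w_n^\tau$. They are Lipschitz by \eqref{smoothing}. Moreover $q_{w_n^\tau}\to q_{w^\tau}$, by the bound on $\Delta$ in \eqref{good}.

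Let $r=\lim r_n$. Then $|x|=r$ by \eqref{apex}. We have $\int_Ld(kx_n,v_n)^2dk\geq r_n^2$ for every $v_n\in Z_n$, and this passes to the limit by equicontinuity. Hence $d(x,T^L)=r$.

For a Lipschitz point $z$ of the original space $Z$, we have $E(x_k)\leq2B(x_k,z_k)+2E(z)$. So \eqref{dissipation} and \eqref{radius} give $r^2\geq1-2d_Z(x,z)^2-8hE(z)$. Thus $r\to1$ as $h\to0$. The maps $Z\to Z_n$ are equivariant and $1$-Lipschitz, and $d_Z(x,\omega_\beta x)\leq2\sin\theta$. To prove Proposition~\ref{angle}(ii), it therefore suffices to show that $d_T(x,\omega_\beta x)=2r\sin\theta$ for small $h$. We fix $h$, rescale so that $r=1$, and work in $T$.

For $H\in\fc$, let $S_H$ be the operator on $\fl$ that equals $0$ on $\fm$ and $\gamma(H)$ on $\fk_\gamma$, for $\gamma\in\Sigma_0^+$.

\begin{lemma}\label{first}
\begin{enumerate}[(i)]
\item There is a homogeneous isometric embedding $H\mapsto w_H$ of $\fc$ in $T$ with $w_{H^\tau}=w^\tau$.
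\item For $\gamma\in\{\alpha,\beta\}$, the projection of $w_H$ to $T^{K_\gamma}$ is $\langle H,H_\gamma\rangle\,w_{H_\gamma}$.
\item There is an $M$-invariant form $Q\geq0$ on $\fl$ such that $q_{w_H}=Q(S_H\,\cdot)$. Moreover $E(w_H)=E(x)\|H\|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{slack} and Proposition~\ref{angle}(i), the point $y$ is the projection of $x$ to the subcone $T^{K_\beta}$, it lies at distance $\sin\theta$ from $x$, and $w^\tau=(1-\tau)x+\tau y$. This gives (i), and (ii) for $\beta$.

Let $z\in T^{K_\alpha}$, and let $x'$ be the midpoint of $2x$ and $2\lambda z$. Then $|x'|^2=1+2\lambda\langle x,z\rangle+O(\lambda^2)$ and $\langle x',y\rangle\geq\cos^2\theta+\lambda\langle z,y\rangle$. As in \eqref{apex}, $d(x',T^L)^2\geq|x'|^2-O(\lambda^2)$. Proposition~\ref{angle}(i) for $(x',y)$ gives, as $\lambda\to0$, the inequality $\langle z,y\rangle\leq\cos^2\theta\,\langle z,x\rangle$. So $y$ projects to $\cos^2\theta\,x$, which gives (ii) for $\alpha$.

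Since $\Theta=0$, equality holds in Lemma~\ref{wirtinger}. Put $a(\tau)=(|u_i|_{w^\tau})_i$. For every subdivision,
\[B(x,y)=|a(1)-a(0)|^2\leq\sum_j\frac{|a(\tau_{j+1})-a(\tau_j)|^2}{\tau_{j+1}-\tau_j}\leq\sum_j\frac{B(w^{\tau_j},w^{\tau_{j+1}})}{\tau_{j+1}-\tau_j}=B(x,y).\]
Hence $a$ is affine, so $|u_i|_{w^\tau}=c_i\gamma_i(H^\tau)$, and the root basis attains every $N(w^\tau,w^{\tau'})$. Lemma~\ref{fidelity} gives realizations $A,A'$ of $q_{w^\tau},q_{w^{1/2}}$ with $\sum\langle Au_i,A'u_i\rangle\geq\sum|Au_i||A'u_i|$. Thus $\gamma_i(H^{1/2})Au_i=\gamma_i(H^\tau)A'u_i$. This proves (iii) for the $H^\tau$. It extends to $\fc$ by homogeneity and by continuity of finite convex functions on open intervals.
\end{proof}

From here on, $\alpha$ and $\beta$ play symmetric roles. In the model, $Q=\|\cdot\|^2$ on $\fm^\perp$. Our aim is to show that $Q$ is no larger than this on $\fk_\beta\oplus\fk_{2\beta}$.

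\subsection{Second order estimates}
\begin{lemma}\label{slope}
Let $\xi\in\fk_\alpha\cap\mathcal D$ with $Q(\xi)>0$. The slope of $|\xi|$ has the same finite value $\sigma$ at all points $w_H$ with $\alpha(H)>0$.
\end{lemma}
\begin{proof}
Write $f(w)=|\xi|_w$. This function is convex on $T$ and affine on the sector. Let $w,w'$ be in the sector and $\lambda<1$. Replacing a test point $z$ by $(1-\lambda)z+\lambda w'$ shows that $\sigma((1-\lambda)w+\lambda w')\geq\sigma(w)$. So the slope is a constant $\sigma$ on the open sector, and $\sigma(y)\leq\sigma$. It is finite by \eqref{good} and Lemma~\ref{curvature}. By homogeneity, it remains to prove that $\sigma(y)\geq\sigma$.

Let $w=w^{1/2}$ and $w_\lambda=(1-\lambda)y+\lambda w$. By Lemma~\ref{first}(iii),
\[q_{w_\lambda}=q_y+\lambda\dot q+O(\lambda^2),\qquad\tr\dot q=0,\qquad\dot q(\xi)=2f(y)(f(w)-f(y)).\]
By Lemma~\ref{first}(ii), the barycenter of $K_\beta w_\lambda$ is $y$. Jensen's inequality shows that the form $\int_{K_\beta}\dot q\circ\Ad(k^{-1})\,dk$ is nonnegative. Its trace is zero, so it vanishes.

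Let $z$ be Lipschitz, put $z_\lambda=(1-\lambda)y+\lambda z$, and let $O$ be a neighborhood of the identity in $K_\beta$, of measure $|O|$. Let $y'$ be the barycenter of the map equal to $kz_\lambda$ on $O$ and to $kw_\lambda$ elsewhere. It is Lipschitz, and $d(y,y')\leq\lambda|O|\,d(w,z)$. Put $\xi_k=\Ad(k^{-1})\xi$, so that $|\xi_k|_y=f(y)$. Jensen's inequality gives
\[f(y')^2\leq f(y)^2+\lambda\int_O\Big(2f(y)\big(|\xi_k|_z-f(y)\big)-\dot q(\xi_k)\Big)dk+O(\lambda^2).\]
On the other hand, $f(y')^2\geq f(y)^2-2f(y)\sigma(y)\,d(y,y')$. The integrand is continuous and equals $2f(y)(f(z)-f(w))$ at the identity. Letting $\lambda\to0$ and then shrinking $O$, we get $f(w)-f(z)\leq\sigma(y)\,d(w,z)$, as required.
\end{proof}

Fix $\xi\in\fk_\alpha\cap\mathcal D$ and put $D=\ad\xi$. Let $\fv$ be the sum of the $\fk_\gamma$ with $\gamma\in\Sigma_0^+\setminus\R\alpha$. It is $K_\alpha$-invariant. On $\fv$, write $D=D_++D_-$ with $D_\pm\fk_\gamma\subset\fk_{\gamma\pm\alpha}$, and put $\Lambda=D_--D_+$. Then
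\[[D,S_H]=\alpha(H)\Lambda\quad\text{on }\fv.\]
In particular $S_{H_\alpha}$ commutes with $D$ on $\fv$, where it is invertible. As $q_x$ is $K_\alpha$-invariant, $D$ is skew-symmetric for $Q|_\fv$.

\begin{lemma}\label{second}
Let $\tau\in(0,1]$ be rational, $H=H^\tau$ and $w_\pm=e^{\pm\eps\xi}w_H$. Along some sequence $\eps\to0$, there are realizations $A_\pm$ of $q_{w_\pm}$ satisfying \eqref{curl}, and realizations $A$ of $Q|_\fv$, such that
\[A_\pm=A\,(S_H\pm\eps\,\alpha(H)\Lambda)+o(\eps)\quad\text{on }\fv.\]
\end{lemma}
\begin{proof}
Let $2\eps$ and $\delta<1$ be powers of $1/2$. Apply Lemma~\ref{two} in $Z_n$ to the points $e^{\pm\eps\xi}w_n^\tau$, whose midpoint we call $m_n$. The realizations converge along the ultrafilter to realizations $A_\pm$ of $q_{w_\pm}$. These satisfy \eqref{curl}, because the functions $U$ are uniformly $C^{1,1}$. Let $\bar q(u)=|(A_++A_-)u|^2/4$, so that $\lim q_{m_n}\leq\bar q$.

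Let $z_n=(1-\delta)x_n+\delta m_n$, and let $m_n'$ be the midpoint of $e^{\pm\eps\xi}w_n^{\delta\tau}$. Denote their limits by $z$ and $m'$, and put $\varphi_\tau(t)=d(w^\tau,e^{t\xi}w^\tau)^2$. The point $z$ is within $\delta\,d(w_+,w_-)/2$ of both points $e^{\pm\eps\xi}w^{\delta\tau}=(1-\delta)x+\delta w_\pm$. By \eqref{CN},
\[4\,d(z,m')^2\leq\delta^2\varphi_\tau(2\eps)-\varphi_{\delta\tau}(2\eps).\]
For fixed $\delta$, the right side is $o(\eps^4)$ by Lemmas~\ref{curvature} and~\ref{slope}. (It is zero if $Q(\xi)=0$.) Lemma~\ref{resolvent}, applied to $e^{\pm\eps\xi}\hat w_n^{\delta\tau}$ and $z_n$, gives in the limit
\[E(w^{\delta\tau})-\lim E(z_n)\leq\tfrac14\rho(\delta\tau,\xi,2\eps)+2R(\delta\tau)\,d(z,m')=\tfrac14\rho(\delta\tau,\xi,2\eps)+o(\eps^2).\]
Put $N_0=\sum_i|u_i|_x|u_i|_{w_H}$. By Lemma~\ref{first} and \eqref{convex},
\begin{align*}
E(w^{\delta\tau})&=(1-\delta)^2E(x)+2\delta(1-\delta)N_0+\delta^2E(w_H),\\
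\lim E(z_n)&\leq(1-\delta)^2E(x)+2\delta(1-\delta)N(q_x,\bar q)+\delta^2E(w_H).
\end{align*}
Therefore
\[\liminf_{\eps\to0}\frac{N_0-N(q_x,\bar q)}{\eps^2}\leq\liminf_{\eps\to0}\frac{\rho(\delta\tau,\xi,2\eps)}{8\delta(1-\delta)\eps^2}.\]
The left side does not depend on $\delta$, so it is nonpositive by \eqref{good}. Along a sequence $\eps\to0$, Lemma~\ref{fidelity} thus gives realizations $A_0$ of $q_x$ with
\[\tr(A_0^*A_+)+\tr(A_0^*A_-)\geq2N_0-o(\eps^2).\]
Compute these traces in the bases $u_i^\pm=e^{\pm\eps D}u_i$. We have $|A_0u_i^\pm|=|u_i|_x$ and $|A_\pm u_i^\pm|=|u_i|_{w_H}$. So each Cauchy--Schwarz inequality $\langle A_0u_i^\pm,A_\pm u_i^\pm\rangle\leq|u_i|_x|u_i|_{w_H}$ is an equality up to $o(\eps^2)$. For $u_i\in\fv$, this means that
\[A_\pm u_i^\pm=\frac{\gamma_i(H)}{\gamma_i(H_\alpha)}A_0u_i^\pm+o(\eps).\]
With $A=A_0S_{H_\alpha}^{-1}$, we get $A_\pm=Ae^{\pm\eps D}S_He^{\mp\eps D}+o(\eps)$ on $\fv$.
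\end{proof}

\subsection{Comparison with the linear model}
\begin{lemma}\label{bound}
We have $Q(u)\leq\|u\|^2$ for all $u\in\fk_\beta\oplus\fk_{2\beta}$.
\end{lemma}
\begin{proof}
We prove the following claim. \emph{If $\beta'\in\{\beta,2\beta\}$ is a root with $\|\beta'\|\geq\|\alpha\|$, then $Q(\xi)=Q(\zeta)\leq1$ for all unit vectors $\xi\in\fk_\alpha$ and $\zeta\in\fk_{\beta'}$.} Together with its analog for $\alpha$ and $\beta$ exchanged, it bounds $Q$ on $\fk_\beta$ and on $\fk_{2\beta}$. If $2\beta$ is a root, these two spaces are $Q$-orthogonal: the element $-1$ of an $\mathrm{SL}_2$ attached to $2\beta$ gives an element of $M$ acting on them by $-1$ and $1$ respectively. So the claim implies the lemma.

We may assume $\xi\in\mathcal D$. As $\alpha-\beta'$ is not a root, Serre's relations show that the components of $\xi,\zeta$ in $\fg_{\pm\alpha},\fg_{\pm\beta'}$ generate a split subalgebra $\fg'$ of type $A_2$, $B_2$ or $G_2$. It has base $\alpha,\beta'$, and $\beta'$ is long. Put $a=\|D\zeta\|^2>0$. Then
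\[[\zeta,D\zeta]=a\xi,\qquad\Lambda\zeta=-D\zeta,\qquad\Lambda D\zeta=-2a\zeta-D^2\zeta.\]
Let $w=w_H$ and $w_\pm$ be as in Lemma~\ref{second}. The function $v\mapsto d(e^vw,w)^2$ is $C^{1,1}$ and equals $q_w(v)+o(\|v\|^2)$, so this expansion can be differentiated once. For $U(g)=d(gw_+,w_-)^2$, we obtain
\begin{equation}\label{dU}
dU(v)=4\eps\,q_w(\xi,v)+o(\eps).
\end{equation}

\emph{Step 1: $Q$ is a multiple of the model.} Insert Lemma~\ref{second} and \eqref{dU} in \eqref{curl}. The terms of order $\eps$ give, for $u,v\in\fv$,
\[Q(\Lambda u,S_Hv)-Q(S_Hu,\Lambda v)+Q(S_H[u,v],\xi)=0.\]
For $u=\zeta$ and $v=D\zeta$, this reads
\[\alpha(H)\big(aQ(\xi)-Q(D\zeta)\big)+2\beta'(H)\big(aQ(\zeta)-Q(D\zeta)\big)=0.\]
Two values of $\tau$ give $Q(\xi)=Q(\zeta)=Q(D\zeta)/a$. Call this number $c$. We may assume $c>0$.

Let $V\subset\fv$ be the sum of the lines $\fg'\cap\fk_{\beta'+j\alpha}$. It has dimension $2$, $3$ or $4$, and $\zeta$ is cyclic for $D$. The eigenvalues of $D$ on $V$ are proportional to $\{\pm i\}$, $\{0,\pm2i\}$ or $\{\pm i,\pm3i\}$. So $V$ has at most two irreducible summands, and they are inequivalent. The invariant form $Q|_V$ is given by one scalar on each. The values $Q(\zeta)=c$ and $Q(D\zeta)=c\|D\zeta\|^2$ force $Q=c\|\cdot\|^2$ on $V$.

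Now take $\tau=1$, so that $w=y$. We claim that $q_y(\xi,v)$ is $c$ times its value in the model for all $v\in[V,V]$. In types $A_2$ and $B_2$, we have $[V,V]\subset\R\xi$. In type $G_2$, we must also consider $v\in\fg'\cap\fk_{2\beta'+3\alpha}$. A reflection in $\exp\R\zeta$ fixes $y$ and sends $\xi,v$ into the lines of $V$ attached to $\beta'+\alpha$ and $\beta'+3\alpha$. So $q_y(\xi,v)=0$, as in the model.

\emph{Step 2: $c\leq1$.} The vectors $\zeta_\pm=e^{\pm\eps D}\zeta\in V$ satisfy $A_\pm\zeta_\pm=0$, since $|\zeta|_y=0$. Hence $(A_+-A_-)(\zeta_+-\zeta_-)=-A_+\zeta_--A_-\zeta_+$, and \eqref{curl} gives
\begin{equation}\label{identity}
dU([\zeta_-,\zeta_+])=q_y(e^{2\eps D}\zeta)+q_y(e^{-2\eps D}\zeta)-|(A_+-A_-)(\zeta_+-\zeta_-)|^2.
\end{equation}
We have $[\zeta_-,\zeta_+]=2\eps a\xi+\eps^3v+O(\eps^5)$ for some $v\in[V,V]$. Also $dU(\xi)=\varphi'(2\eps)$, where $\varphi(t)=d(y,e^{t\xi}y)^2$. By \eqref{dU} and Lemma~\ref{second}, along a sequence $\eps\to0$,
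\begin{multline}\label{fourth}
2\eps a\,\varphi'(2\eps)=q_y(e^{2\eps D}\zeta)+q_y(e^{-2\eps D}\zeta)\\
-16\eps^4\alpha(H)^2Q(\Lambda D\zeta)-4\eps^4q_y(\xi,v)+o(\eps^4).
\end{multline}
Formula \eqref{fourth} also holds in the model. There \eqref{identity} holds with $A_\pm u=[u,w_\pm]$, and $\|[u,[\xi,H]]\|=\alpha(H)\|\Lambda u\|$ for $u=D\zeta$. By Step 1, each explicit term on the right of \eqref{fourth} is $c$ times its value in the model.

In the model, the orbit of $H=\cos\theta\,H_\beta$ under $e^{t\xi}$ is a circle of radius $b=\sin\theta\cos\theta$, traversed with some angular speed $\nu$. The analog of $\varphi$ is $\varphi_0(t)=4b^2\sin^2(\nu t/2)$. Thus $|\xi|_y=\sqrt c\,b\nu$ and $\varphi'(2\eps)=c\,\varphi_0'(2\eps)+o(\eps^3)$ along our sequence. Lemma~\ref{curvature}(ii) now gives $\sigma=\nu$. The point $\cos^2\theta\,x$ is fixed by $\exp\R\xi$ and lies at distance $b$ from $y$. So $\nu=\sigma\geq|\xi|_y/b=\sqrt c\,\nu$.
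\end{proof}

\begin{proof}[Proof of Proposition~\ref{angle}(ii)]
The orbit $K_\beta H_\alpha\subset\fp$ is the sphere of center $\cos\theta\,H_\beta$ and radius $\sin\theta$ in an affine subspace parallel to $\R\beta\oplus\fp_\beta\oplus\fp_{2\beta}$. The stabilizer of $H_\alpha$ in $K_\beta$ is $M$, so the map $kH_\alpha\mapsto kx\in T$ is well defined. By Lemma~\ref{bound}, it does not increase lengths. Its image lies at distance $\sin\theta$ from $y$. Composing with $\log_y$, we see that $\angle_y(x,kx)$ is at most the corresponding angle in the model.

The cosine of the model angle has mean zero over $K_\beta$. Since $y$ is the barycenter of $K_\beta x$, the mean of $\cos\angle_y(x,kx)$ is nonpositive by \eqref{bary}. So the two angles agree for all $k$. For $k=\omega_\beta$ they equal $\pi$, and thus $d_T(x,\omega_\beta x)=2\sin\theta$.
\end{proof}

\section{Convex orbits}
\begin{lemma}\label{dual}
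In the setting of Proposition~\ref{angle}, let $p\notin Z^{K_\alpha}\cup Z^{K_\beta}$, with projections $p_\alpha,p_\beta$ to these sets. Then $\angle_p(p_\alpha,p_\beta)\leq\pi-\theta$. If equality holds and $\theta<\pi/2$, then $p_\beta$ is the midpoint of $[p,\omega_\beta p]$.
\end{lemma}
\begin{proof}
Let $o$ be the projection of $p_\alpha$ to $Z^L$. If $o\in\{p_\alpha,p_\beta\}$, the angle at $p$ is at most $\pi/2$ and there is nothing to prove. Otherwise, by \eqref{bary}, $\log_op_\alpha$ projects to the apex in $(T_oZ)^L$. Apply Proposition~\ref{angle} in $T_oZ$ to this point and to the multiples of $\log_op_\beta$. We get $\angle_o(p_\alpha,p_\beta)\geq\theta$, and $\angle_o(p_\alpha,\omega_\beta p_\alpha)=2\theta$ if equality holds with $\theta<\pi/2$.

The triangles $(o,p,p_\alpha)$ and $(o,p,p_\beta)$ have angles at least $\pi/2$ at $p_\alpha$ and $p_\beta$. Hence
\[\angle_p(p_\alpha,p_\beta)\leq\pi-\angle_o(p_\alpha,p)-\angle_o(p,p_\beta)\leq\pi-\theta.\]
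In the equality case both triangles are flat and right-angled, and
\[\angle_o(p,\omega_\beta p)\geq2\theta-2\angle_o(p_\alpha,p)=2\angle_o(p,p_\beta).\]
So $d(p,\omega_\beta p)\geq2\,d(o,p)\sin\angle_o(p,p_\beta)=2\,d(p,p_\beta)$.
\end{proof}

We write $|g|$ for the translation length of an isometry $g$, and $\mathrm{Min}(g)$ for the set where it is attained.

\begin{proof}[Proof of Theorem~\ref{orbit}]
Let $\alpha_1,\dots,\alpha_r$ be the simple roots, $\vartheta$ the highest root and $\alpha_0=-\vartheta$. Since $r\geq2$, any two of $\alpha_0,\dots,\alpha_r$ form an admissible pair. Up to a scalar there is exactly one linear relation between them, and its coefficients are positive. In particular, each of them is non-orthogonal to another one.

Fix $t>0$ and put $a_t=\exp(t\vartheta^\vee)$. Let $K_i=K_{\alpha_i}$ and $\omega_i=\omega_{\alpha_i}$ for $i\geq1$, and let
\[K_0=a_{t/2}K_\vartheta a_{t/2}^{-1},\qquad\omega_0=a_{t/2}\,\omega_\vartheta\,a_{t/2}^{-1}=a_t\omega_\vartheta.\]
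Any two of the hyperplanes $\{\alpha_i=0\}$, $i\geq1$, and $\{\vartheta=t\}$ meet. So each pair $(K_i,K_j)$ is conjugate to $(K_{\alpha_i},K_{\alpha_j})$ by an element of $\exp\fa$, and Lemma~\ref{dual} applies to it.

The groups $K_1,\dots,K_r$ generate $K$, and $\fk$ is a maximal subalgebra, so $K_0,\dots,K_r$ generate $G$. By Baire's theorem, every compact subset of $G$ lies in a finite product of them. By non-evanescence, for $k\geq1$ the convex function
\[\Psi_k(p)=d(p,Z^{K_0})^2+k\sum_{i\geq1}d(p,Z^{K_i})^2\]
has bounded sublevel sets. Let $p$ be a minimizer and $p_i$ its projection to $Z^{K_i}$. Then $p$ is the barycenter of the $p_i$ with weights $k_0=1$ and $k_i=k$ for $i\geq1$. Put $b_i=k_i\,d(p,p_i)$. Lemma~\ref{dual} and \eqref{bary} give
\[0\leq\Big\|\sum_ib_i\frac{\alpha_i}{\|\alpha_i\|}\Big\|^2\leq\sum_{i,j}k_ik_j\langle\log_pp_i,\log_pp_j\rangle\leq0.\]
So either all $b_i$ vanish, or all are positive and equality holds in Lemma~\ref{dual} for every pair. In both cases each $p_i$ is the midpoint of $[p,\omega_ip]$. It is therefore also the projection of $p$ to the larger set $Z^{\omega_i}$.

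Define $\Psi_k'$ like $\Psi_k$, with $Z^{\omega_i}$ in place of $Z^{K_i}$. Inequality \eqref{Resh}, applied to $p$, $p'$ and their projections, gives
\[d(p',Z^{\omega_i})^2\geq d(p',p_i)^2-2\,d(p,p')^2.\]
Thus $\Psi_k'(p')\geq\Psi_k'(p)-O(d(p,p')^2)$. By convexity $p$ minimizes $\Psi_k'$, and so $\min\Psi_k=\min\Psi_k'$.

The Weyl conjugates of $a_t$ commute, and translation lengths do not change on restriction to an invariant closed convex subset. So for $\eps>0$, the set of points moved at most $|a_t|+\eps$ by all these conjugates is nonempty. It is closed, convex and invariant under the compact group $N_K(\fa)$, which therefore fixes a point $w$ in it. We have $4\Psi_k'(w)=d(w,\omega_0w)^2=d(w,a_tw)^2$. Hence $4\min\Psi_k\leq|a_t|^2$.

The sets $\{4\Psi_k\leq|a_t|^2\}$ are thus nonempty, bounded, closed and convex, and they decrease with $k$. A point $z$ of their intersection is $K$-fixed and satisfies
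\[d(z,a_tz)=d(z,\omega_0z)\leq2\,d(z,Z^{K_0})\leq|a_t|.\]
We have proved that $Z^K\cap\mathrm{Min}(a_t)$ is nonempty for every $t>0$. This set is bounded, because $K$ and $a_t$ generate $G$. Since $\mathrm{Min}(a_t)\subset\mathrm{Min}(a_{2t})$, some $z\in Z^K$ lies in $\mathrm{Min}(a_t)$ for all $t=2^{-n}$.

Let $C\ni z$ be the intersection of the sets $\mathrm{Min}(a)$, where $a$ ranges over the Weyl conjugates of these $a_t$. Such elements $a$ generate a dense subgroup of $\exp\fa$, and they act on $C$ as Clifford translations. By \cite[II.6.15]{BH} and continuity, $\exp\fa$ acts on $C$ by translations of a Hilbert factor. So $H\mapsto d(z,e^Hz)^2$ is a quadratic form on $\fa$. It is Weyl invariant, hence equal to $\lambda^2\|H\|^2$ for some $\lambda\geq0$. The decomposition $G=K\exp(\fa)K$ concludes the proof.
\end{proof}

We shall use Monod's splitting theorem \cite[Theorem 9]{Monod}: a non-evanescent action of a product $G_1\times\dots\times G_k$ on a CAT(0) space preserves a nonempty closed convex subspace that splits equivariantly as a product of $G_i$-spaces. The action on each factor is again non-evanescent.

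\begin{proof}[Proof of Theorem~\ref{main}]
After passing to a finite cover, $G$ is the product of its simple factors $G_i$. Let $K$ be a maximal compact subgroup. Replacing $Y$ by the closed convex hull of an orbit $\Gamma y_0$, we may assume that $Y$ is separable.

By \cite[\S2]{Shalom}, there is a fundamental domain $F$ for $\Gamma$ whose cocycle has square-integrable word length. Define $f_0\colon G\to Y$ by $f_0(\gamma g)=\gamma y_0$ for $g\in F$. Let $Z$ be the space of measurable $\Gamma$-equivariant maps $f\colon G\to Y$ with $d(f,f_0)\in L^2(\Gamma\backslash G)$. It is a CAT(0) space on which $G$ acts continuously by right translations \cite{Monod}.

This action is non-evanescent. We recall the argument. By convexity, there are a finite set $S\subset\Gamma$ containing $1$ and constants $c,c'>0$ with $\max_{\gamma\in S}d(\gamma y,y)\geq c\,d(y,y_0)-c'$. Let $O\subset F$ be relatively compact of positive measure. As $G$ has property (T), there is a compact Kazhdan set $\Omega\supset O^{-1}SO$. Let $f$ range over a set of points of $Z$ with bounded displacement under $\Omega$. Then $\int_{O\times O}d(f(g),\gamma f(g'))^2$ is bounded for $\gamma\in S$, and hence so is $\int_Od(f(g),\gamma f(g))^2$. Thus the function $\psi=d(f,f_0)$ is bounded in $L^2(O)$. It also has bounded displacement under $\Omega$ in $L^2(\Gamma\backslash G)$, so it stays at bounded distance from the constants. Therefore $\|\psi\|_2$ is bounded.

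The splitting theorem and Theorem~\ref{orbit} give a $K$-fixed point $f\in Z$ with $d(f,hf)=d_\lambda(K,hK)$ for all $h\in G$. Here $d_\lambda$ is the pseudo-metric on $G/K$ obtained by multiplying the metric of the $i$-th factor by some $\lambda_i\geq0$.

For $0\neq H\in\fa$, the point $f$ is the midpoint of $e^{\pm H}f$. Midpoints in $Z$ are taken pointwise, so the function $g\mapsto d(f(g),f(ge^H))$ on $\Gamma\backslash G$ is $e^H$-invariant. By Moore's ergodicity theorem it is essentially constant. The Cartan decomposition and Fubini's theorem then give $d(f(g),f(g'))=d_\lambda(gK,g'K)$ for almost all $(g,g')$. So $f$ agrees almost everywhere with a distance preserving map $(G/K,d_\lambda)\to Y$, which is $\Gamma$-equivariant by continuity. As $\Gamma$ has no fixed point, some $\lambda_i$ is positive.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{telescopic}]
By \cite[Proposition 1.8]{CL}, the action is non-evanescent and there is a minimal invariant closed convex subspace $Y'$. For $k=1$, Theorem~\ref{main} applies. Let $k\geq2$. The Euclidean factor of $Y'$ has finite dimension. The first cohomology of $\Gamma$ with finite dimensional real coefficients vanishes \cite[Chapter IX]{Margulis}, so $\Gamma$ fixes a point in this factor, which is trivial by minimality. By \cite[Corollary 1.9]{CL}, whose hypotheses on the lattice hold by \cite[Theorem 7]{Monod}, the action on $Y'$ extends continuously to $G$. We apply the splitting theorem, and then Theorem~\ref{orbit} to each factor of rank at least $2$.
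\end{proof}

\section{Fixed point properties}
Let $\Gamma$ be as in Theorem~\ref{main}. It has property (T), so it has a finite generating set $S$ and no nonzero homomorphism to $\R$. For an action on $Y$, put $\delta(y)=\max_{\gamma\in S}d(\gamma y,y)$. The group $\Gamma$ acts on every ultralimit of $(Y,y_n)$ with $\delta(y_n)$ bounded. We call \emph{limit of $Y$} any $\Gamma$-space obtained by finitely many such steps. Ultralimits, rescaled or not, do not increase the dimension \cite[\S2.1]{CL}.

\begin{lemma}\label{limit}
If $Y$ has finite dimension, then some limit of $Y$ contains a $\Gamma$-fixed point or a rescaled isometric copy of an irreducible factor of $G/K$.
\end{lemma}
\begin{proof}
Among the limits of $Y$, choose an invariant closed convex subspace $Y'\times\R^k$, with trivial action on $\R^k$ and $k$ maximal. If the action on $Y'$ is evanescent, then $\delta$ is uniformly bounded on a sequence of segments of $Y'$ whose lengths tend to infinity. The ultralimit of $Y'$ based at their midpoints contains a line whose ends are fixed. Its parallel set is an invariant subspace $Y''\times\R$, and $\Gamma$ acts on $\R$ by translations, hence trivially. This contradicts the maximality of $k$. So either $Y'$ contains a fixed point or Theorem~\ref{main} applies to it.
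\end{proof}

\begin{proof}[Proof of Corollary~\ref{fixed}]
(i) We use a standard rescaling argument \cite{Gromov}. Assume that there is no fixed point. For each $n$, there is $y_n$ such that $\delta\geq\delta(y_n)/2$ on the ball of radius $n\delta(y_n)$ around $y_n$. Otherwise, successive halvings of $\delta$ would give a Cauchy sequence converging to a fixed point. In an ultralimit of $(Y,d/\delta(y_n),y_n)$, and in all its limits, we have $\delta\geq1/2$ and the dimension is less than $d$. This contradicts Lemma~\ref{limit}.

(ii) In such a complex, a geodesic of bounded length lies in a bounded number of cells \cite[Chapter I.7]{BH}. So every limit of $Y$ is a complex with the same shapes, whose cells are limits of cells. Each of its points has a neighborhood isometric to a ball around the apex of a Euclidean or hyperbolic cone. A convex Riemannian subspace must therefore have constant curvature, which excludes the factors of $G/K$. By Lemma~\ref{limit}, $\Gamma$ fixes a point in some limit, so it stabilizes a cell there. As $S$ is finite, $\Gamma$ stabilizes a cell of $Y$ and fixes its circumcenter.
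\end{proof}

\begin{thebibliography}{BBBS26}
\bibitem[BBBS26]{BBBS} Saar Bader, Shaked Bader, U. Bader and R. Sauer, \emph{Fixed point properties and cohomology of Banach representations of arithmetic groups}, arXiv:2609.24951.
\bibitem[BH99]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[CL10]{CL} P.-E. Caprace and A. Lytchak, \emph{At infinity of finite-dimensional CAT(0) spaces}, Math. Ann. 346 (2010).
\bibitem[CLL04]{CLL} E. Carlen, E. Lieb and M. Loss, \emph{A sharp analog of Young's inequality on $S^N$ and related entropy inequalities}, J. Geom. Anal. 14 (2004).
\bibitem[CM09a]{CM1} P.-E. Caprace and N. Monod, \emph{Isometry groups of non-positively curved spaces: structure theory}, J. Topol. 2 (2009).
\bibitem[CM09b]{CM2} P.-E. Caprace and N. Monod, \emph{Isometry groups of non-positively curved spaces: discrete subgroups}, J. Topol. 2 (2009).
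\bibitem[Cor92]{Corlette} K. Corlette, \emph{Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. 135 (1992).
\bibitem[DJ02]{DJ} J. Dymara and T. Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. 150 (2002).
\bibitem[DP12]{DP} T. Delzant and P. Py, \emph{K\"ahler groups, real hyperbolic spaces and the Cremona group}, Compos. Math. 148 (2012).
\bibitem[Duc15]{Duchesne} B. Duchesne, \emph{Superrigidity in infinite dimension and finite rank via harmonic maps}, Groups Geom. Dyn. 9 (2015); arXiv:1206.1964, whose numbering we follow.
\bibitem[FC95]{FC} C. Fuchs and C. Caves, \emph{Mathematical techniques for quantum communication theory}, Open Syst. Inf. Dyn. 3 (1995).
\bibitem[GKM08]{GKM} T. Gelander, A. Karlsson and G. Margulis, \emph{Superrigidity, generalized harmonic maps and uniformly convex spaces}, Geom. Funct. Anal. 17 (2008).
\bibitem[Gro03]{Gromov} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. 13 (2003).
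\bibitem[GS92]{GS} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).
\bibitem[IN05]{IN} H. Izeki and S. Nayatani, \emph{Combinatorial harmonic maps and discrete-group actions on Hadamard spaces}, Geom. Dedicata 114 (2005).
\bibitem[Jos95]{Jost} J. Jost, \emph{Convex functionals and generalized harmonic maps into spaces of non positive curvature}, Comment. Math. Helv. 70 (1995).
\bibitem[Kas11]{Kassabov} M. Kassabov, \emph{Subspace arrangements and property T}, Groups Geom. Dyn. 5 (2011).
\bibitem[KS93]{KS} N. Korevaar and R. Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993).
\bibitem[Mar91]{Margulis} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem[May98]{Mayer} U. Mayer, \emph{Gradient flows on nonpositively curved metric spaces and harmonic maps}, Comm. Anal. Geom. 6 (1998).
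\bibitem[Mon06]{Monod} N. Monod, \emph{Superrigidity for irreducible lattices and geometric splitting}, J. Amer. Math. Soc. 19 (2006).
\bibitem[MP14]{MP} N. Monod and P. Py, \emph{An exotic deformation of the hyperbolic space}, Amer. J. Math. 136 (2014).
\bibitem[MSY93]{MSY} N. Mok, Y.-T. Siu and S.-K. Yeung, \emph{Geometric superrigidity}, Invent. Math. 113 (1993).
\bibitem[Sha00]{Shalom} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. 141 (2000).
\bibitem[Stu03]{Sturm} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003).
\bibitem[Wan98]{Wang} M.-T. Wang, \emph{A fixed point theorem of discrete group actions on Riemannian manifolds}, J. Differential Geom. 50 (1998).
\end{thebibliography}

\end{document}
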